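\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{ax}{Axiom}
\renewcommand{\labelenumi}{(\alph{enumi})}
\def\St{\mathsf{St}}\def\Eff{\mathsf{Eff}}\def\Transf{\mathsf{Transf}}
\def\Face{\mathsf{Face}}\def\Pos{\mathsf{Pos}}\def\Hom{\mathsf{Hom}}
\def\CP{\mathsf{CP}}\def\QT{\mathsf{QT}}\def\Lin{\mathsf{L}}
\def\Tr{\operatorname{Tr}}\def\Ad{\operatorname{Ad}}\def\id{\mathrm{id}}
\def\K{\mathbb K}\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\tI{\mathcal I}\def\tK{\mathcal K}\def\tM{\mathcal M}\def\tN{\mathcal N}
\def\tP{\mathcal P}\def\tS{\mathcal S}\def\tT{\mathcal T}\def\tU{\mathcal U}
\def\tV{\mathcal V}\def\tW{\mathcal W}

\title{Dilation of states and processes:\\ a classification of the theories with purification}
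\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The purification principle is known to imply an operational analogue of Stinespring's theorem. We show that, in convex finite-dimensional causal theories, it implies the Hilbert space theorem itself. Such a theory satisfies purification if and only if it is real or complex quantum theory with an abelian superselection rule and Bose or Fermi exchange signs, in which the charges of each system form a finite group and occur with equal multiplicity. We assume nothing about local tomography, the purity of composite processes, or the existence of sharp measurements.
\end{abstract}

\section{Introduction}

Noise in quantum theory can always be attributed to an environment. A mixed state is part of a pure state, a channel is part of a reversible evolution \cite{stine}, and a measurement is part of a projective measurement \cite{naimark,ozawa}. The first statement makes sense in any operational-probabilistic theory. Together with a uniqueness clause it is the \emph{Purification Principle} of Chiribella, D'Ariano and Perinotti \cite{cdp10}, who used it to derive operational counterparts of the other two. Our starting point is Chiribella's formulation \cite{chiribella14}: if a causal theory satisfies purification, has faithful states, and can model the readout of outcomes, then every transformation has a pure dilation, unique up to a reversible transformation of the environment. That theorem does not say what the pure dilations are, or which theories it applies to.

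Answers are known under additional axioms. Complex quantum theory was derived in \cite{cdp11} from purification, local tomography and further postulates, and Nakahira \cite{nakahira} has recently shown that purification and local tomography suffice. Less is known without local tomography. Barnum, Lee, Scandolo and Selby \cite{blss} proved that the individual systems are Euclidean Jordan algebras if one adds \emph{purity preservation} (composites of pure transformations are pure) and \emph{pure sharpness} (on each system, some pure effect occurs with certainty on some state). Tull \cite{tull} obtained real or complex quantum theory by assuming, among other things, a dagger compact structure, kernels, and purity preservation. Other theories with purification do exist, such as fermionic theory \cite{fermi}, doubled quantum theory, and coherent dits \cite{cs16,cs17}.

In the following we determine all of them. We work with theories that are convex, closed and finite-dimensional, and our only axioms are causality and purification. Theorem~\ref{thm:main} says that these axioms hold exactly when, for one field $\K\in\{\R,\C\}$ and one abelian group $\Gamma$ of charges,
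\begin{itemize}
\item[1.] each system is a Hilbert space over $\K$, split into superselection sectors of equal dimension that are labelled by a finite subgroup of $\Gamma$;
\item[2.] the tests are all the quantum instruments whose Kraus operators have definite charge;
\item[3.] systems compose by the tensor product, with exchange signs fixed by a homomorphism $\Gamma\to\Z_2$.
\end{itemize}
The operational Stinespring theorem thereby becomes the concrete one, with an optimal environment, and the projective dilations of Naimark and Ozawa follow. The readout axiom of \cite{chiribella14} and the two extra axioms of \cite{blss} become theorems. The reconstruction from purification and local tomography in \cite{nakahira} is the case $\K=\C$, $\Gamma=0$.

Several parts of the proof come from earlier work. The state-transformation isomorphism is due to \cite{cdp10}. Proving homogeneity through infinitesimal automorphisms, and then applying a theorem of Barnum, Ududec and van de Wetering \cite{buw}, is also the strategy of \cite{nakahira}; our construction of the automorphisms is different and needs no local tomography. The removal of global phases is close in spirit to \cite{tull}, and the recovery of $\Gamma$ is an abelian analogue of the Doplicher--Roberts theorem \cite{dr}. To our knowledge, the derivation of purity preservation from purification alone and the classification are new.

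\section{The framework}

\subsection{Transformations and tests}

We use the framework of \cite{cdp10,chiribella14}. A theory $\Theta$ has a set of systems and a strict symmetric monoidal category (SMC) of transformations, with unit $I$. Certain finite lists $\{\tM_x\}_{x\in\mathsf X}\subset\Transf(A\to B)$ are \emph{tests}. Identities and swaps are tests, and tests are closed under sequential and parallel composition. Transformations $I\to A$ and $A\to I$ are \emph{states} and \emph{effects}. Transformations $I\to I$ are probabilities, which compose by multiplication and sum to $1$ over a test.

We work in the quotient theory, where $\tM$ is identified with the table of all probabilities $e\circ(\tM\otimes\tI_R)\circ\rho$, with $R$ an arbitrary system. Transformations then span real vector spaces $\Transf_\R(A\to B)$, and both compositions are bilinear. For states and effects these spaces are written $\St_\R(A)$ and $\Eff_\R(A)$; each separates the points of the other. We write $AB$ for $A\otimes B$, and we omit the symbol $\circ$, identities, and reorderings of factors when the types make them clear.

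\subsection{Causality}

\begin{ax}[Causality]
Each system $A$ has an effect $\Tr_A$ such that the effects of every test $A\to I$ sum to $\Tr_A$.
\end{ax}

Consequently $\Tr_{AB}=\Tr_A\otimes\Tr_B$. The marginal $\Tr_B\tau$ of a state $\tau$ of $AB$ is written $\tau_A$. A transformation with $\Tr\tM=\Tr$ is \emph{deterministic}, or a \emph{channel}. A transformation is \emph{reversible} if it is an isomorphism.

\subsection{Regular theories}

We call a causal theory \emph{regular} if it meets the following background conditions, which are customary in reconstructions of quantum theory.
\begin{itemize}
\item[R1.] For each system $A$, the space $\St_\R(A)$ is finite-dimensional, there is a deterministic state, and every state is a multiple of a deterministic state. Some system has two distinct deterministic states.
\item[R2.] Every transformation occurs in a test. If $\{\tM_x\}_{x\in\mathsf X}$ is a test and $g:\mathsf X\to\mathsf Y$ is a map of finite sets, then $\{\sum_{g(x)=y}\tM_x\}_{y\in\mathsf Y}$ is a test.
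\item[R3.] The tests of a given type and outcome set form a convex set. If all the probabilities of a sequence of such tests converge, then the limits are the probabilities of a test.
\end{itemize}

\subsection{Processes, faces, and purity}

The nonnegative multiples of transformations form convex cones $\Transf_+(A\to B)$, which define an order $\le$. We call their elements \emph{processes}. From now on ``state'' and ``effect'' refer to elements of the cones $\St_+(A)$ and $\Eff_+(A)$. The deterministic states form a compact base of $\St_+(A)$.

Every effect is bounded by a multiple of $\Tr$, so a process with $\Tr\tM=0$ is zero. It follows that a channel is a test with one outcome. A reversible transformation is a channel, because $\Tr=\Tr\tU^{-1}\tU\le\Tr\tU\le\Tr$.

The face generated by $\tM$ is $\Face(\tM)=\{\tN: 0\le\tN\le c\tM\text{ for some }c>0\}$. We call $\tM$ \emph{pure} if this face contains only multiples of $\tM$, and \emph{mixed} otherwise. Zero counts as pure. A \emph{dilation} of $\tM:A\to B$ is a process $\tV:A\to BE$ with $\Tr_E\tV=\tM$.

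\section{Purification}

\begin{ax}[Purification \cite{cdp10}]
Every state has a pure dilation. If two pure states $\Psi,\Psi'$ of $AB$ have the same marginal on $A$, then $\Psi'=\tU\Psi$ for a reversible transformation $\tU$ of $B$.
\end{ax}

The case $A=I$ says that any two deterministic pure states of a system are related by a reversible transformation. We refer to this as \emph{transitivity}.

\subsection{Graded quantum theories}

Let $\K$ be $\R$ or $\C$. A \emph{phase} is an element of $\K$ of modulus one. For a finite-dimensional $\K$-vector space $V$, let $\Pos(V)$ be the convex cone generated by the tensors $[v]=v\otimes\bar v$. For a Hilbert space this is the cone of positive operators. One has $[v]=[w]$ iff $v$ and $w$ differ by a phase, and bilinear maps of spaces induce bilinear maps of these cones.

Fix an abelian group $\Gamma$ and a homomorphism $\pi:\Gamma\to\Z_2$. Consider finite-dimensional Hilbert spaces $H=\bigoplus_{\gamma\in\Gamma}H_\gamma$ over $\K$. An operator $K:H\to H'$ is \emph{homogeneous of degree $\delta$}, written $K\in\Hom_\delta(H,H')$, if $KH_\gamma\subseteq H'_{\gamma+\delta}$ for all $\gamma$. We write $\pi(K)=\pi(\delta)$, and likewise for vectors. Degrees add in tensor products. The product of homogeneous operators and the swap are
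\begin{equation}\label{eq:sign}
(K\otimes K')(x\otimes y)=(-1)^{\pi(K')\pi(x)}Kx\otimes K'y,\qquad x\otimes y\mapsto(-1)^{\pi(x)\pi(y)}\,y\otimes x .
\end{equation}
Let $\Ad K$ be the map $Z\mapsto KZK^\dagger$, defined on all operators $Z$ on $H$. The maps $\Ad K$ with $K$ homogeneous generate a cone
\begin{equation}\label{eq:cp}
\CP(H,H')\;\cong\;\bigoplus_{\delta\in\Gamma}\Pos\big(\Hom_\delta(H,H')\big),\qquad \Ad K\leftrightarrow[K].
\end{equation}
Parallel composition is the bilinear extension of $\Ad K\otimes\Ad K'=\Ad(K\otimes K')$. The laws of an SMC hold for homogeneous operators up to an overall sign, so they hold exactly for the cones.

Call $H$ \emph{uniform} if $\Gamma_H=\{\gamma:H_\gamma\ne0\}$ is a subgroup of $\Gamma$ and the nonzero $H_\gamma$ all have the same dimension. Tensor products of uniform spaces are uniform. The theory $\QT(\K,\Gamma,\pi)$ has the uniform spaces as systems, and its tests are the lists in $\CP(H,H')$ with trace-preserving sum. Its states are the block-diagonal positive operators.

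We say that $\Theta$ is a \emph{graded quantum theory} if there is a strong symmetric monoidal functor $G$ from $\Theta$ to some $\QT(\K,\Gamma,\pi)$ that is a linear bijection on every cone of processes, and such that a list is a test iff its image is a test. Thus $\Theta$ may omit some systems of $\QT(\K,\Gamma,\pi)$, but it has all the tests between the systems it contains. We write $H_A=G(A)$.

For $\Gamma=0$ one gets real or complex quantum theory. The data $(\C,\Z_2,\id)$ give fermionic theory, $(\C,\Z_2,0)$ gives doubled quantum theory, and $(\C,\Z_d,0)$ gives the coherent dits of a fixed dimension $d$.

\begin{proposition}\label{prop:models}
Every graded quantum theory satisfies Causality and Purification.
\end{proposition}

\begin{proof}
Causality holds with the usual trace. Diagonalize a state as $\rho=\sum_ip_i[x_i]$ in a homogeneous orthonormal basis. By uniformity, the same space has a homogeneous orthonormal basis with $\deg x_i'=-\deg x_i$. The vector $\sum_i\sqrt{p_i}\,x_i\otimes x_i'$ has degree zero and purifies $\rho$.

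Let $v,v'\in H\otimes H'$ have degrees $c,c'$ and the same marginal on $H$, with a nonzero block in some degree $\gamma_0$. Then $c-\gamma_0$ and $c'-\gamma_0$ lie in $\Gamma_{H'}$, and so does $c'-c$. By uniformity $H'$ has a unitary of degree $c'-c$. After applying it we may assume $c=c'$. For each $\gamma$, the components of $v$ and $v'$ in $H_\gamma\otimes H'_{c-\gamma}$ now have the same partial trace, so they differ by a unitary of $H'_{c-\gamma}$. The direct sum of these unitaries maps $v$ to $v'$.
\end{proof}

The map $K\mapsto\sum_iKx_i\otimes x_i'$ is injective and preserves degrees, so distinct elements of \eqref{eq:cp} have distinct probability tables. Hence $\QT(\K,\Gamma,\pi)$, made strict in the usual way, is a quotient theory. It plainly satisfies R1--R3.

\section{Consequences of purification}

In this section and the next, $\Theta$ is a regular causal theory that satisfies Purification.

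\subsection{Product states}

The purity of a product of pure states is usually assumed, or deduced from local tomography. It follows from Purification.

\begin{proposition}\label{prop:prod}\leavevmode
\begin{enumerate}
\item If one marginal of a pure state of $AB$ is pure, so is the other.
\item A product of pure states is pure.
\item A state with a pure marginal is a product. In particular, if $\alpha\neq0$ is a pure state of $A$, then $\rho\mapsto\alpha\otimes\rho$ is an isomorphism of $\St_+(B)$ onto a face of $\St_+(AB)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may take the given states to be deterministic.

(a) Let $\Psi$ and $\alpha=\Psi_A$ be pure, and pick a deterministic pure state $\beta$ of $B$. The states with marginals $\alpha$ and $\beta$ form a closed face of the set of deterministic states. This face contains $\alpha\otimes\beta$, so it has an extreme point $\Psi'$, which is pure. By uniqueness $\Psi=\tU\Psi'$, and $\Psi_B=\tU\beta$ is pure.

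(b) Let $\alpha,\beta$ be pure and let $\Psi$ be a purification of $\alpha\otimes\beta$ on $ABC$. We use (a) three times. Since $\Psi_A$ is pure, $\Psi_{BC}$ is pure. Since $\Psi_{BC}$ has the pure marginal $\beta$, the state $\Psi_C$ is pure. Therefore $\Psi_{AB}=\alpha\otimes\beta$ is pure.

(c) By (b) and uniqueness, a pure state with pure marginal $\alpha$ has the form $\alpha\otimes\tU\beta$. Any state with marginal $\alpha$ is a sum of pure states whose marginals are multiples of $\alpha$, so it is a product too. The states whose marginal is a multiple of $\alpha$ form a face.
\end{proof}

\subsection{The state-transformation isomorphism}

For each system fix a deterministic state $\omega_A$ in the interior of $\St_+(A)$, and a purification $\Phi_A$ on $A\tilde A$. Let $\tilde\omega_A$ be its marginal on $\tilde A$. The next proposition is essentially that of \cite{cdp10,chiribella14}. We give a proof that uses neither local tomography nor a readout axiom.

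\begin{proposition}\label{prop:choi}\leavevmode
\begin{enumerate}
\item Let $\Psi$ be a pure state of $AB$, and let $\tau$ be a state of $AC$ with $\tau_A\in\Face(\Psi_A)$. Then $\tau=\tN\Psi$ for a process $\tN:B\to C$, which can be chosen pure if $\tau$ is pure.
\item The map $\tM\mapsto\tM\Phi_A$ is an isomorphism of $\Transf_+(A\to B)$ onto a face of $\St_+(B\tilde A)$. In particular these cones are closed and finite-dimensional, and $\tM$ is pure iff $\tM\Phi_A$ is pure.
\item Every finite list of processes with $\sum_x\Tr\tM_x=\Tr$ is a test.
\item Every process $\tM$ has a pure dilation. Two pure dilations with the same environment $E$ differ by a reversible transformation of $E$. For any pure dilation $\tV$ one has $\Face(\tM)=\{e\tV:e\in\Eff_+(E)\}$.
\item Every channel has a pure dilation $\tU(\tI\otimes\eta)$, with $\tU$ reversible and $\eta$ a deterministic pure state.
\end{enumerate}
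\end{proposition}

\begin{proof}
Take $\Psi$ deterministic, and suppose first that $\tau_A=\Psi_A$. Let $\Xi$ purify $\tau$ on $ACD$, and let $\eta$ and $\beta$ be deterministic pure states of $CD$ and $B$. The states $\Psi\otimes\eta$ and $\Xi\otimes\beta$ are pure and have the same marginal on $A$. So for a reversible $\tU$ on $BCD$,
\begin{equation}\label{eq:ext}
\tau=\Tr_{BD}\,\tU(\Psi\otimes\eta).
\end{equation}

Next let $\{\tau_x\}$ be a finite list of states of $AC$ with $\sum_x(\tau_x)_A=\Psi_A$. By R1 and convexity, some system has distinct deterministic states $\zeta_x$, one for each $x$. By R2 and the law of large numbers there are tests $\{c^{(n)}_x\}$ on $n$ copies with $c^{(n)}_x(\zeta_y^{\otimes n})\to\delta_{xy}$. Apply \eqref{eq:ext} to $\sum_x\tau_x\otimes\zeta_x^{\otimes n}$ and measure the copies. This gives tests $\{\tN^{(n)}_x\}$ of type $B\to C$ with $\tN_x^{(n)}\Psi\to\tau_x$. If $\tau_A\in\Face(\Psi_A)$, then $\epsilon\tau$ and $(\Psi_A-\epsilon\tau_A)\otimes\omega_C$ form such a list for small $\epsilon>0$.

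Taking $\Psi=\Phi_A$, we see that every state of every system $AR$ is a limit of states $\tN\Phi_A$ with $\tN:\tilde A\to R$. So $\tM\mapsto\tM\Phi_A$ is injective on $\Transf_\R(A\to B)$, and all such spaces are finite-dimensional. The tests $\{\tN_x^{(n)}\}$ are bounded, so a subsequence converges. By R3 there is a test with
\begin{equation}\label{eq:steer}
\tN_x\Psi=\tau_x\quad\text{for all }x .
\end{equation}
This proves the first claim of (a).

Apply that claim with the roles of $A$ and $\tilde A$ exchanged. The image in (b) is then the set of states whose marginal on $\tilde A$ lies in $\Face(\tilde\omega_A)$, and this set is a face. Hence every process is a finite sum of pure ones. If $\tau$ is pure in (a), a multiple of one pure summand of $\tN$ already produces $\tau$.

Part (c) follows from \eqref{eq:steer} with $\tau_x=\tM_x\Phi_A$, and injectivity. By (b), pure dilations of $\tM$ correspond to purifications of $\tM\Phi_A$. So (d) follows from Purification and from (a) with $C=I$. Part (e) is \eqref{eq:ext} for $\tau=\tM\Phi_A$.
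\end{proof}

Any two pure dilations can be given the same environment by appending pure states. We will do so without comment.

\subsection{Purity preservation}

Let $\tS_A$ be the swap of $AA$ and let $\tT_A=\frac12(\tI+\tS_A)$. For deterministic pure states $\alpha,\alpha'$, the state $\tT_A(\alpha\otimes\alpha')$ is pure iff $\alpha=\alpha'$. Let $\tV_A:AA\to AAE$ be a dilation of $\tT_A$ as in Proposition~\ref{prop:choi}(e). It maps pure states to pure states, also in the presence of other systems. Proposition~\ref{prop:prod}(a) gives
\begin{equation}\label{eq:swap}
\big(\tV_A(\alpha\otimes\alpha')\big)_E\ \text{is pure}\quad\Longleftrightarrow\quad\alpha=\alpha' .
\end{equation}
This will play the role of the quantum swap test \cite{bcww}.

\begin{proposition}\label{prop:pure}
Sequential and parallel composites of pure processes are pure.
\end{proposition}

\begin{proof}
Let $\Psi$ be a pure state of $AB$ and $b$ a pure effect on $B$. We first show that $\rho=b\Psi$ is pure, and we may assume $\rho\ne0$.

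The state $\Psi^{\otimes2}$ is invariant under $\tS_A\otimes\tS_B$, so $\tT_A\Psi^{\otimes2}=\tT_B\Psi^{\otimes2}$. Choose $\tV_A$ and $\tV_B$ with the same environment $E$. By uniqueness of purification,
\begin{equation}\label{eq:twosides}
\tV_A\Psi^{\otimes2}=\tW\,\tV_B\Psi^{\otimes2}
\end{equation}
for a reversible $\tW$ on $E$.

The state $(b\otimes b)\tV_B\Phi_B^{\otimes2}$ of $\tilde B\tilde BE$ has marginal $(b\Phi_B)^{\otimes2}$, which is pure by Propositions~\ref{prop:choi}(b) and \ref{prop:prod}(b). So it equals $(b\Phi_B)^{\otimes2}\otimes\xi$ for a deterministic state $\xi$ of $E$. Write $\Psi=\tN\Phi_B$ with $\tN:\tilde B\to A$. Applying $\tN\otimes\tN$ gives $(b\otimes b)\tV_B\Psi^{\otimes2}=\rho^{\otimes2}\otimes\xi$. Thus $b\otimes b$ turns \eqref{eq:twosides} into
\[
\tV_A\,\rho^{\otimes2}=\rho^{\otimes2}\otimes\tW\xi .
\]

Let $r(\tau)=\dim\Face(\tau)$. By Proposition~\ref{prop:prod}(c) and the form of $\tV_A$, the value of $r$ on the left side is $r(\rho^{\otimes2})$. Products of linearly independent states are linearly independent, so its value on the right side is at least $r(\rho^{\otimes2})\,r(\tW\xi)$. Hence $\tW\xi$ is pure. For any deterministic pure $\alpha,\alpha'\in\Face(\rho)$, the marginal of $\tV_A(\alpha\otimes\alpha')$ on $E$ lies in $\Face(\tW\xi)$ and is therefore pure. By \eqref{eq:swap}, $\alpha=\alpha'$. So $\rho$ is pure.

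Now let $\tP$ be any pure process. By R2 it lies in the face of a channel, so Proposition~\ref{prop:choi}(d,e) gives $\tP=e\,\tU(\tI\otimes\eta)$ for an effect $e$. Since $\tP$ is pure, we may replace $e$ by a multiple of one of its pure summands. The first part then shows that $\tP\otimes\tI_R$ maps pure states to pure states for every $R$. The claim follows from Proposition~\ref{prop:choi}(b).
\end{proof}

\subsection{Exclusion of pure states}

A second use of the swap produces effects that vanish on a prescribed pure state.

\begin{proposition}\label{prop:zero}\leavevmode
\begin{enumerate}
\item If $\beta$ is a pure state and the state $\rho$ is not a multiple of $\beta$, then some effect $b$ has $b(\beta)=0<b(\rho)$.
\item If $\rho$ is a mixed state and $a$ is a pure effect, then $a(\tau)=0$ for some nonzero $\tau\in\Face(\rho)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For $\beta=0$ take $b=\Tr$. Otherwise, passing to a pure summand of $\rho$, we may assume that $\beta$ and $\rho$ are distinct deterministic pure states of $A$. Write $\tT=\tT_A$. Since $\tT^2=\tT$, the closed cone
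\[
\mathcal C=\{\tN\in\Face(\tT):\tN=\tT\tN\tT\}
\]
is closed under composition, and it spans an algebra with unit $\tT$.

The structure of $\mathcal C$ follows from a classical argument of Stone and Kadison \cite{kadison}. The linear functionals on the algebra that are nonnegative on $\mathcal C$ and equal to $1$ on $\tT$ form a compact convex set, which spans the dual space. Let $\chi$ be an extreme point and let $\tN\in\mathcal C$, with $\tN\le c\tT$. The functional $\chi(\tN\,\cdot\,)$ lies between $0$ and $c\chi$, so it equals $\chi(\tN)\chi$. The extreme points are thus characters. Distinct characters are linearly independent, so the extreme points form a basis $\chi_1,\dots,\chi_k$ of the dual space, and there are no other characters. The dual basis $\Pi_1,\dots,\Pi_k$ lies in $\mathcal C$, because $\mathcal C$ is closed.

Put $\tau=\tT(\beta\otimes\rho)$, and for $\tN\in\Face(\tT)$ define
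\[
\lambda(\tN)=\Tr\tN(\beta\otimes\beta),\qquad\mu(\tN)=\Tr\tN\tau .
\]
Both functionals equal $1$ on $\tT$ and are unchanged by $\tN\mapsto\tT\tN\tT$. Since $\tT$ fixes the pure state $\beta\otimes\beta$, we have $\tN(\beta\otimes\beta)=\lambda(\tN)\,\beta\otimes\beta$. So $\lambda$ restricts to a character, say $\chi_1$.

Suppose that $\mu(\Pi_j)=0$ for all $j\ne1$. Then $\mu=\lambda$ on $\mathcal C$, and hence on $\Face(\tT)$. Taking $\tN=e\tV_A$ for all effects $e$ on $E$, we find that $\tV_A\tau$ and $\tV_A(\beta\otimes\beta)$ have the same marginal on $E$. That marginal is pure by \eqref{eq:swap}. Since $\beta\otimes\rho\le2\tau$, the marginal of $\tV_A(\beta\otimes\rho)$ on $E$ is pure too, contradicting \eqref{eq:swap}. So $\mu(\Pi_j)>0$ for some $j\ne1$. The effect $b=\Tr\Pi_j(\beta\otimes\tI_A)$ then has $b(\beta)=\lambda(\Pi_j)=0$ and $b(\rho)=\mu(\Pi_j)>0$.

(b) Let $\Psi$ purify $\rho$ on $AB$. The state $a\Psi$ is pure and $\Psi_B$ is mixed. By (a) there is an effect with $b(a\Psi)=0<b(\Psi_B)$. Take $\tau=b\Psi$.
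\end{proof}

\subsection{No restriction on effects}

\begin{proposition}\label{prop:dual}
$\Eff_+(A)$ is the whole dual cone of $\St_+(A)$.
\end{proposition}

\begin{proof}
Let $\sigma$ be a state on which every nonzero effect is positive. We show that $\sigma$ is an interior point. Let $\Sigma$ purify $\sigma$ on $AC$, and write $\Sigma=\tN\Phi_A$ with $\tN:\tilde A\to C$ pure. If a process $\tM$ with input $A$ has $\tM\Sigma=0$, then $\Tr\tM$ vanishes on $\sigma$, so $\tM=0$.

We claim that pure processes $\tP,\tP':A\to E$ with $\tP\Sigma=\tP'\Sigma$ are equal. We may assume $\tP\Sigma\ne0$. Choose a pure effect $g$ with $g(\tP\Sigma)>0$. If $\tP\ne\tP'$, they are not proportional, so $(\tP+\tP')\Phi_A$ is mixed. Apply Proposition~\ref{prop:zero}(b) to this state and the pure effect $g\tN$. It yields a nonzero $\tM\in\Face(\tP+\tP')$ with $g(\tM\Sigma)=0$. But $\tM\Sigma$ is a multiple of the pure state $\tP\Sigma$. So $\tM\Sigma=0$, a contradiction.

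Now let $a,a'$ be effects with $a\Sigma=a'\Sigma$, and let $\tP,\tP':A\to E$ be pure dilations of them. The pure states $\tP\Sigma$ and $\tP'\Sigma$ have the same marginal on $C$, so $\tU\tP\Sigma=\tP'\Sigma$ for a reversible $\tU$ on $E$. By the claim $\tU\tP=\tP'$, and so $a=a'$. Hence $a\mapsto a\Sigma$ is injective on $\Eff_\R(A)$. A functional $a$ that vanishes on $\Face(\sigma)$ satisfies $c(a\Sigma)=a(c\Sigma)=0$ for every effect $c$ on $C$, so it is zero. Thus $\Face(\sigma)$ spans $\St_\R(A)$, and $\sigma$ is interior.

Finally, suppose that $v\notin\St_+(A)$ is nonnegative on all effects. The segment from $\omega_A$ to $v$ meets the boundary of $\St_+(A)$ at a state on which all nonzero effects are positive, which is impossible. So $\St_+(A)$ is the dual of $\Eff_+(A)$. The latter cone is closed, and the proposition follows.
\end{proof}

\subsection{Homogeneity}

A cone is \emph{homogeneous} if its linear automorphisms act transitively on its interior. We use two known results about a closed, pointed, generating cone $C$ in finite dimension.
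\begin{itemize}
\item If a linear map $D$ satisfies $a(D\rho)\ge0$ whenever $\rho\in C$, $a\in C^*$ and $a(\rho)=0$, then $\exp(tD)C\subseteq C$ for all $t\ge0$ \cite{sv}.
\item If $C$ is homogeneous, and the automorphisms preserving some base act transitively on the extreme points of that base, then $C$ is the cone of squares of a Euclidean Jordan algebra \cite{buw}.
\end{itemize}

\begin{proposition}\label{prop:jordan}
Every cone $\St_+(A)$ is homogeneous, and is the cone of squares of a Euclidean Jordan algebra.
\end{proposition}

\begin{proof}
By transitivity and \cite{buw}, it suffices to prove homogeneity. We may assume $\dim\St_\R(A)\ge2$. Let $\mathfrak g$ be the Lie algebra of the automorphism group of the cone; it contains the identity. We show that $\beta\in\mathfrak g\omega$ for every interior state $\omega$ and every deterministic pure state $\beta$. All orbits in the interior are then open, so there is only one.

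Write $\omega=p\beta+\sigma$ with $\sigma\geq 0$ and $p>0$ maximal. Then $\sigma$ is a nonzero boundary state. By Proposition~\ref{prop:dual}, some nonzero pure effect $b$ vanishes on $\sigma$. As $b(\omega)>0$, we can rescale it so that $b(\beta)=1$. Let $\tK=\beta b$, which is pure, and let $\tV:A\to AE$ be a pure dilation of $\tI+\tK$.

The pure state $\tV\beta$ has marginal $2\beta$ on $A$. If $\Sigma$ purifies $\sigma$, then $\tK\Sigma=0$, so $\tV\Sigma$ has marginal $\Sigma$. Proposition~\ref{prop:prod} gives
\[
\tV\beta=\beta\otimes\lambda,\qquad\tV\sigma=\sigma\otimes\lambda',
\]
where $\lambda$ is pure, $\Tr\lambda=2$ and $\Tr\lambda'=1$. There is an effect $e_1$ with $e_1\tV=\tK$, and it has $e_1(\lambda)=1$ and $e_1(\lambda')=0$. So $\lambda'$ is not a multiple of $\lambda$.

Let $f$ be any effect on $A\tilde A$ with $f(\Phi_A)=0$, and let $\tP$ be a pure dilation of $f$. Then $\tP\Phi_A=0$. One marginal of the pure state $\tP\tV\Phi_A$ is therefore the pure state $\tP\tK\Phi_A$. So the other marginal, $f\tV\Phi_A$, is a pure state of $E$. As $f$ varies, these states form a convex cone of pure states, which must lie in a single ray $\R_+\nu$. Every state of $A$ has the form $\rho=c\Phi_A$ for an effect $c$. Taking $f=a\otimes c$, we obtain for all states $\rho$ and effects $a$
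\begin{equation}\label{eq:ray}
a(\rho)=0\quad\Longrightarrow\quad a\tV\rho\in\R_+\nu .
\end{equation}

The vector $\lambda-\lambda'$ is not in $\R\nu$. Otherwise, having trace one, it would be a state, and $\lambda$ would be mixed. So there is $e\in\Eff_\R(E)$ with $e(\nu)=0$ and $e(\lambda-\lambda')=1$. Let $D$ be the linear map $e\tV$ on $\St_\R(A)$. By \eqref{eq:ray}, $a(\rho)=0$ implies $a(D\rho)=0$. By Proposition~\ref{prop:dual} and \cite{sv}, applied to $\pm D$, we have $D\in\mathfrak g$. Finally
\[
D\omega=p\,e(\lambda)\beta+e(\lambda')\sigma=e(\lambda')\,\omega+p\beta ,
\]
so $\beta\in\mathfrak g\omega$.
\end{proof}

\section{From cones to Hilbert spaces}

\subsection{Sectors}

We use the following facts about Euclidean Jordan algebras \cite{fk}. The cone of squares is homogeneous and is self-dual for the trace inner product. Its extreme rays are spanned by the primitive idempotents. A \emph{frame} is a set of orthogonal primitive idempotents with sum $1$, and every idempotent is the sum of part of a frame. The faces are the sets $\Face(q)=\{\rho\ge0:\langle1-q,\rho\rangle=0\}$ with $q$ idempotent.

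The algebra is a direct sum of simple algebras. In a simple algebra the primitive idempotents form a connected set. A simple algebra of rank $n\ge2$ has dimension $n+dn(n-1)/2$ for an integer $d\ge1$, and its faces of rank at least two are cones of simple algebras with the same $d$. For $d=1$ it consists of the real symmetric matrices, and for $d=2$ of the complex Hermitian matrices.

Choose the Jordan structure of each system so that $\Tr_A$ is its trace, which is possible by homogeneity. The deterministic pure states are then the primitive idempotents. For such a state put $\alpha^\dagger=\langle\alpha,\cdot\rangle$. By Proposition~\ref{prop:dual}, the pure effects are the multiples of these. By the Cauchy--Schwarz inequality, $\alpha^\dagger$ is the only pure effect $a\le\Tr$ with $a(\alpha)=1$. Together with Proposition~\ref{prop:pure}, this gives
\begin{equation}\label{eq:dagger}
(\alpha\otimes\beta)^\dagger=\alpha^\dagger\otimes\beta^\dagger,\qquad(\tU\alpha)^\dagger\,\tU=\alpha^\dagger\quad\text{for reversible }\tU .
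\end{equation}
In particular, products of frames are frames.

We call the cones of the simple summands \emph{sectors}. For nonzero pure states we write $\alpha\sim\alpha'$ if they lie in the same sector. A nonzero pure effect is nonzero on exactly one sector. The sectors of a face are its nonzero intersections with the sectors of the whole cone. So Proposition~\ref{prop:prod}(c) gives, for nonzero pure states,
\begin{equation}\label{eq:cancel}
\alpha\sim\alpha'\quad\Longleftrightarrow\quad\alpha\otimes\beta\sim\alpha'\otimes\beta .
\end{equation}
Hence all products of states from sectors $s$ and $t$ lie in one sector $st$, which has faces isomorphic to $s$ and to $t$.

\subsection{Linearity}

\begin{proposition}\label{prop:linear}
There is a field $\K\in\{\R,\C\}$, and a trace-preserving identification of each sector $s$ with $\Pos(H_s)$ for a Hilbert space $H_s$ over $\K$, such that the following hold.
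\begin{enumerate}
\item On each sector $s$, a pure process acts as $[x]\mapsto[Kx]$, where $K:H_s\to H_{s'}$ is linear and $s'$ is a sector of the output.
\item For all sectors $s,t$ there is a linear isometry $J:H_s\otimes H_t\to H_{st}$ with $[x]\otimes[y]=[J(x\otimes y)]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Two sectors $s,t$ of rank at least two are faces of $st$, so they have the same $d$. Let $q$ be an idempotent of rank two in $s$. Then $q\otimes q$ is an idempotent of rank four in $ss$, and its face contains all products of elements of $\Face(q)$. Thus $(2+d)^2\le4+6d$, so $d\le2$. (Dimension counts of this kind are standard; see \cite{bgw,nakahira}.) We take $\K=\C$ if $d=2$ occurs, and $\K=\R$ otherwise.

(a) Let $\tP$ be pure, and let $H_1\subseteq H_s$ be the support of the effect $\Tr\tP$ in $s$. If $H_1=0$, take $K=0$. In general $\tP$ is a pure dilation of $\Tr\tP$, so the effects $b\tP$ fill $\Face(\Tr\tP)$. Their restrictions to $s$ are exactly the positive operators supported in $H_1$. Hence $\tP[x]$ depends only on the projection of $x$ to $H_1$, and $\tP$ is injective on $\Pos(H_1)$.

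Moreover $\tP$ maps faces onto faces. Indeed, if $\Sigma$ purifies $\sigma$, then $\tP\Sigma$ purifies $\tP\sigma$, and both $\tP\,\Face(\sigma)$ and $\Face(\tP\sigma)$ consist of the states $c\tP\Sigma$ with $c$ an effect on the purifying system. So $\tP$ maps $\Pos(H_1)$ isomorphically onto a face of a single sector $s'$. Every linear isomorphism between two cones of positive operators over $\K$ has the form $[x]\mapsto[Kx]$, with $K$ linear or, if $\K=\C$, antilinear \cite{schneider}. This settles the real case.

Let $\K=\C$. An operator $K$ of rank at most one can be chosen linear. For rank at least two, exactly one alternative holds, and we put $\epsilon(\tP,s)=1$ if $K$ is linear and $-1$ if it is antilinear. These signs multiply under composition whenever the composite has rank at least two. Fix a sector $t$ of rank at least two and a deterministic pure state $\beta\in t$. For each sector $s$ of rank at least two put
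\[
c(s)=\epsilon(\tI\otimes\beta,s)\;\epsilon(\alpha\otimes\tI,t),
\]
where $\alpha\in s$ is deterministic and pure. This does not depend on $\alpha$, because $\alpha$ ranges over a connected set, while the maps induced by linear and by antilinear isometries form disjoint compact sets.

Suppose that $\tP$ maps $s$ to $s'$ with rank at least two, and choose $\alpha$ with $\tP\alpha\ne0$. Multiply the signs in the two identities
\[
(\tP\otimes\tI)(\tI\otimes\beta)=(\tI\otimes\beta)\tP,\qquad(\tP\otimes\tI)(\alpha\otimes\tI)=\tP\alpha\otimes\tI .
\]
The factor $\epsilon(\tP\otimes\tI,st)$ occurs twice and cancels, leaving $c(s)=c(s')\,\epsilon(\tP,s)$. Replace $H_s$ by its complex conjugate whenever $c(s)=-1$. Every $K$ then becomes linear.

(b) Let $x_1,\dots,x_n$ be an orthonormal basis of $H_s$. By (a), the map $[x_i]\otimes(\cdot)$ is induced by a linear isometry $R_i:H_t\to H_{st}$. The $R_i$ have orthogonal ranges by \eqref{eq:dagger}. Likewise, for each unit vector $y\in H_t$, the map $(\cdot)\otimes[y]$ is induced by a linear isometry $L_y$. Thus $L_yx_i=\theta_i(y)R_iy$ for phases $\theta_i(y)$. Fix $y_0$ and choose the phases of the $R_i$ so that $\theta_i(y_0)=1$. For $x=\sum_ix_i$, Eq.~\eqref{eq:dagger} gives
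\[
n\,|\langle y_0,y\rangle|=|\langle L_{y_0}x,L_yx\rangle|=\Big|\sum_i\theta_i(y)\Big|\,|\langle y_0,y\rangle| .
\]
If $\langle y_0,y\rangle\ne0$, the phases $\theta_i(y)$ are therefore all equal. So $J(x_i\otimes y)=R_iy$ has the required property for these $y$, and by continuity for all $y$.
\end{proof}

\subsection{Composition of pure processes}

By Proposition~\ref{prop:choi}(b), each cone $\Transf_+(A\to B)$ is also a direct sum of sectors $\Pos(L)$, where $L$ is a subspace of the Hilbert space of a sector of $B\tilde A$. We write $[f]$ for the pure process given by $f\in L$, and extend the notation $\sim$ to processes.

\begin{proposition}\label{prop:comp}
Let $\alpha,\alpha'$ and $\beta,\beta'$ be deterministic pure states of $A$ and $B$, respectively.
\begin{enumerate}
\item For any two composable sectors of processes there is a bilinear map $m$, with values in the space of a single sector, such that $[g][f]=[m(g,f)]$. The same holds for parallel composition.
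\item If $\tP$ is pure and $\beta^\dagger\tP\alpha\ne0$, then $\tP\sim\beta\alpha^\dagger$.
\item $\beta'\alpha'^\dagger\sim\beta\alpha^\dagger$ if and only if $\beta'\otimes\alpha\sim\beta\otimes\alpha'$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $q$ be the idempotent with $\Face(q)=\Face(\tilde\omega_B)$. By \eqref{eq:dagger}, $1\otimes q$ is an idempotent, and its complement $1\otimes(1-q)$ is orthogonal to $\Phi_B$. So $\Phi_B$ lies in $\Face(1\otimes q)=\Face(\omega_B\otimes\tilde\omega_B)$. By Proposition~\ref{prop:choi}(a), a pure effect $h$ on the two middle factors of $\Phi_B\otimes\Phi_B$ leaves the outer factors in the state $\Phi_B$. By Proposition~\ref{prop:choi}(b), this is the teleportation identity $h(\Phi_B\otimes\tI_B)=\tI_B$. Hence for $\tP:A\to B$ and $\tP':B\to C$,
\[
\tP'\tP\,\Phi_A=h\,(\tP'\Phi_B\otimes\tP\Phi_A).
\]
Since products of frames are frames, $\omega_A\otimes\omega_{A'}$ is interior. So $\Phi_{AA'}=\tN(\Phi_A\otimes\Phi_{A'})$ for a pure process $\tN$ with input $\tilde A\tilde A'$. For $\tP$ and $\tP'$ with inputs $A$ and $A'$,
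\[
(\tP\otimes\tP')\,\Phi_{AA'}=\tN(\tP\Phi_A\otimes\tP'\Phi_{A'}).
\]
In both displays, the right side is a product of states followed by a fixed pure process. Proposition~\ref{prop:linear} provides $m$.

(b) Write $\alpha=c\Phi_A$ with $c$ pure. The pure effect $\beta^\dagger\otimes c$ is nonzero on both $\tP\Phi_A$ and $\beta\alpha^\dagger\Phi_A$.

(c) Let $\tilde\alpha$ be the deterministic pure state proportional to $\alpha^\dagger\Phi_A$, and define $\tilde\alpha'$ in the same way. The pure effect $\alpha^\dagger\otimes\tilde\alpha^\dagger$ is nonzero on $\Phi_A$ and on $\alpha\otimes\tilde\alpha$. Hence $\alpha\otimes\tilde\alpha\sim\Phi_A\sim\alpha'\otimes\tilde\alpha'$. The first relation in (c) means $\beta'\otimes\tilde\alpha'\sim\beta\otimes\tilde\alpha$. By \eqref{eq:cancel} it is equivalent to $\beta'\otimes\alpha\otimes\tilde\alpha'\sim\beta\otimes\alpha\otimes\tilde\alpha$. The right side here lies in the sector of $\beta\otimes\alpha'\otimes\tilde\alpha'$. Cancelling $\tilde\alpha'$ gives the second relation.
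\end{proof}

\subsection{Fixing the phases}

So far, vectors and bilinear maps are defined only up to phases. We fix the phases with reference states. A \emph{pointed system} is a pair $X=(A,\alpha)$ with $\alpha$ a deterministic pure state of $A$. For $Y=(B,\beta)$ put $X\otimes Y=(AB,\alpha\otimes\beta)$. The unit is $\mathbf 1=(I,1)$.

Let $\Lin(X,Y)$ be the vector space of the sector of $\Transf_+(A\to B)$ that contains $\beta\alpha^\dagger$. We call the pure processes in this sector \emph{neutral} from $X$ to $Y$. Choose a vector $u_{YX}\in\Lin(X,Y)$ with $[u_{YX}]=\beta\alpha^\dagger$.

\begin{proposition}\label{prop:cat}
The spaces $\Lin(X,Y)$ are the morphisms of a $\K$-linear strict SMC $\Lin$, and $f\mapsto[f]$ preserves identities, swaps, and both compositions.
\end{proposition}

\begin{proof}
Define the two compositions by Proposition~\ref{prop:comp}(a). By \eqref{eq:dagger}, a sequential or parallel composite of processes $[u]$ is again a process $[u]$. So the bilinear maps take values in the correct spaces, and their phases can be fixed by
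\[
u_{ZY}\,u_{YX}=u_{ZX},\qquad u_{YX}\otimes u_{Y'X'}=u_{Y\otimes Y',X\otimes X'} .
\]

A reversible $\tU$ with $\tU\alpha=\beta$ is pure, and it is neutral by Proposition~\ref{prop:comp}(b). Let $\hat\tU$ be the unique vector with $[\hat\tU]=\tU$ and $\hat\tU u_{XX}=u_{YX}$. Then $\hat\tU u_{XZ}=u_{YZ}$ for all $Z$. By \eqref{eq:dagger}, $u_{ZY}\hat\tU$ equals $u_{ZX}$ up to a phase, and composing with $u_{XX}$ shows that this phase is $1$. By uniqueness, $\tU\mapsto\hat\tU$ preserves both compositions. We take $\hat\tI$ and $\hat\tS$ as the identities and swaps. They inherit the equations that hold among identities and swaps in $\Theta$.

The remaining axioms are associativity and unit laws for both compositions, the interchange law, and naturality of the swap. Each asserts the equality of two multilinear maps $m,m'$. In each case $[m(f,g,\dots)]=[m'(f,g,\dots)]$ for all arguments, and $m=m'\ne0$ when all arguments are vectors $u$. Near that point $m'=\theta m$, where $\theta$ is a function of modulus one. It is continuous, and for $\K=\C$ it is holomorphic, so it is locally constant. Thus the polynomials $m$ and $m'$ agree on an open set, and hence everywhere.
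\end{proof}

\subsection{Charges}

Let $X=(A,\alpha)$, and let $\psi$ be a deterministic pure state of $A$. By Proposition~\ref{prop:comp}(b),
\begin{equation}\label{eq:diag}
\psi\psi^\dagger\sim\tI_A\sim\alpha\alpha^\dagger .
\end{equation}
So $\psi\psi^\dagger=[p]$ for some $p\in\Lin(X,X)$, and $p^2$ equals $p$ up to a phase. Exactly one choice of $p$ is idempotent; call it $p_\psi$. Uniqueness gives $p_\psi\otimes p_\phi=p_{\psi\otimes\phi}$.

We now split idempotents. That is, we pass to the linear SMC whose objects are pairs $(X,p)$ with $p$ idempotent, and whose morphisms $(X,p)\to(Y,q)$ are the $f$ with $f=qfp$. An object $(X,p_\psi)$ is called a \emph{line} and is written $(X,\psi)$. A morphism $f:(X,\psi)\to(Y,\phi)$ is \emph{unitary} if $[f]=\phi\psi^\dagger$. Let $\Lin'$ be the full subcategory of objects that are finite direct sums of lines. It is closed under tensor products.

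\begin{proposition}\label{prop:charge}\leavevmode
\begin{enumerate}
\item If $\{\psi_i\}$ is a frame of $A$, then $X=\bigoplus_i(X,\psi_i)$. In particular $\Lin\subseteq\Lin'$.
\item The isomorphism classes of lines form an abelian group $\Gamma$. For some homomorphism $\pi:\Gamma\to\Z_2$ there is a full and faithful $\K$-linear strong symmetric monoidal functor $F$ from $\Lin'$ to the category of $\Gamma$-graded vector spaces and maps of degree zero, with the swap \eqref{eq:sign}. It sends a line $\ell$ of class $\gamma$ to a one-dimensional Hilbert space of degree $\gamma$. It preserves unitaries between lines, and the isomorphisms $F\ell\otimes F\ell'\to F(\ell\otimes\ell')$ are unitary.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For $i\ne j$ we have $[p_{\psi_i}p_{\psi_j}]=0$, so $p_{\psi_i}p_{\psi_j}=0$. Hence $r=\id_X-\sum_ip_{\psi_i}$ satisfies $[r]\psi_j=0$ for every $j$. The effect $\Tr[r]$ thus vanishes on the interior state $\sum_j\psi_j$, and $r=0$.

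(b) For a morphism $f:(X,\psi)\to(Y,\phi)$, the process $[f]$ is a multiple of $\phi\psi^\dagger$. So the space of such morphisms has dimension at most one. It is nonzero iff $\phi\psi^\dagger$ is neutral, since $[f]=\phi\psi^\dagger$ implies $[p_\phi fp_\psi]=\phi\psi^\dagger$. By Proposition~\ref{prop:comp}(c),
\begin{equation}\label{eq:lines}
\Hom\big((X,\psi),(Y,\phi)\big)\ne0\quad\Longleftrightarrow\quad\phi\otimes\alpha\sim\beta\otimes\psi .
\end{equation}
After a swap, this condition is symmetric in the two lines. Composites and tensor products of unitaries are unitary, and so are the identities and swaps of lines. Hence each nonzero morphism between lines is a multiple of a unitary, and lines and unitaries form a symmetric monoidal groupoid. The automorphisms of its unit are the phases.

By \eqref{eq:diag} and Proposition~\ref{prop:comp}(c), $\psi\otimes\alpha\sim\alpha\otimes\psi$. So \eqref{eq:lines} gives $((A,\alpha),\psi)\otimes((A,\psi),\alpha)\cong\mathbf1$. Every line is therefore invertible, and the groupoid is a \emph{Picard groupoid}.

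We use the classification of Picard groupoids \cite{sinh,js}. A Picard groupoid has an abelian group $\Gamma$ of isomorphism classes, an abelian group $M$ of automorphisms of the unit, and a homomorphism $k:\Gamma\to M$ with $k(\gamma)^2=1$, given by the swap of an object with itself. For two Picard groupoids, every isomorphism between these triples is induced by a symmetric monoidal equivalence.

Here $M$ is the group of phases, so $k=(-1)^\pi$ for a homomorphism $\pi:\Gamma\to\Z_2$. The one-dimensional $\Gamma$-graded Hilbert spaces, with unitaries of degree zero and the swap \eqref{eq:sign}, form a Picard groupoid with the same triple. We obtain a symmetric monoidal equivalence $F$ that preserves degrees and commutes with multiplication by phases. It extends linearly to all morphisms between lines. It then extends to direct sums, whose morphisms are matrices of morphisms between lines. Both extensions are full, faithful and symmetric monoidal, because the two compositions are bilinear.
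\end{proof}

\section{Classification and dilation}

\subsection{The theories with purification}

\begin{theorem}\label{thm:main}
A regular causal theory satisfies Purification if and only if it is a graded quantum theory.
\end{theorem}

\begin{proof}
One direction is Proposition~\ref{prop:models}. For the other, take $\K,\Gamma,\pi,F$ as above. For each pointed system $X$ choose a frame, and give $FX\cong\bigoplus_iF(X,\psi_i)$ the inner product of the orthogonal sum. We must extend $F$ from neutral processes to all processes.

\emph{Cones.} Let $X=(A,\alpha)$ and $Y=(B,\beta)$, and let $\ell=(Z,\psi)$ be a line of class $\gamma$. Choose a unit vector $v\in F\ell$. For $f\in\Hom(X,\ell\otimes Y)$ we can write
\[
[f]=\psi\otimes\tP_f,\qquad F(f)\,x=v\otimes K_fx ,
\]
where $\tP_f:A\to B$ is pure and $K_f\in\Hom_{-\gamma}(FX,FY)$. The map $f\mapsto K_f$ is a linear bijection, since $F$ is full and faithful. Neither $\tP_f$ nor $\Ad K_f$ changes if we choose another $v$, or compose $f$ with a unitary $\ell\to\ell'$.

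The processes $\tP_f$ are exactly the pure $\tP$ for which $\psi\otimes\tP$ is neutral from $X$ to $Z\otimes Y$. Indeed, if $[f']=\psi\otimes\tP$, then $f=(p_\psi\otimes\id)f'$ has $\tP_f=\tP$. By \eqref{eq:cancel}, these processes are either just zero, or all the pure elements of one sector. In the second case $[f]\mapsto\tP_f$ is a linear isomorphism of $\Pos(\Hom(X,\ell\otimes Y))$ onto that sector.

Each sector arises from exactly one class $\gamma$. To see this, note that it contains a process $\phi\chi^\dagger$, by Proposition~\ref{prop:comp}(b). The process $(\psi\otimes\phi)\chi^\dagger$ is neutral iff $(X,\chi)\cong\ell\otimes(Y,\phi)$, and this equation has exactly one solution in the group $\Gamma$. Choosing a line $\ell_\gamma$ in each class and using \eqref{eq:cp}, we get a linear isomorphism
\[
G:\ \Transf_+(A\to B)\;\cong\;\bigoplus_{\gamma\in\Gamma}\Pos\big(\Hom(X,\ell_\gamma\otimes Y)\big)\;\cong\;\CP(FX,FY),\qquad G(\tP_f)=\Ad K_f .
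\]

\emph{Composition.} Let $f:X\to\ell\otimes Y$. For $g:Y\to\ell'\otimes Y'$, the morphism $h=(\id_\ell\otimes g)f$ has $\tP_h=\tP_g\tP_f$, and $K_h=K_gK_f$ up to a phase. For $g:X'\to\ell'\otimes Y'$, let $h$ be $f\otimes g$ followed by the swap of $Y$ and $\ell'$. Then $\tP_h=\tP_f\otimes\tP_g$. Under the monoidal isomorphisms of $F$, the operator $K_h$ is, up to a phase,
\[
x\otimes y\ \mapsto\ (-1)^{\pi(K_g)(\pi(K_f)+\pi(x))}\,K_fx\otimes K_gy ,
\]
which is $\pm K_f\otimes K_g$ by \eqref{eq:sign}. By bilinearity, $G$ preserves both compositions of all processes. For $\ell=\mathbf1$ we have $G[f]=\Ad F(f)$, so $G$ preserves identities and swaps, and inherits the coherence conditions from $F$.

\emph{Tests.} Let $\{\psi_i\}$ be the chosen frame, and regard $f=p_{\psi_i}$ as a morphism $X\to(X,\psi_i)\otimes\mathbf1$. Then $\tP_f=\psi_i^\dagger$ and $K_f=\langle v_i,\cdot\rangle$, where the $v_i$ form an orthonormal basis of $FX$. Summing over $i$ shows that $G(\Tr_A)$ is the usual trace. Since $\Tr_{AB}=\Tr_A\otimes\Tr_B$, the isomorphisms $FX\otimes FY\to F(X\otimes Y)$ are unitary. By Causality and Proposition~\ref{prop:choi}(c), a list of processes is a test iff its image under $G$ has trace-preserving sum.

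We have defined $G$ on the category of pointed systems and arbitrary processes. Forgetting the point is a symmetric monoidal equivalence from this category to the processes of $\Theta$. Choosing one point for each system therefore gives a strong symmetric monoidal functor on $\Theta$, with $H_A=F(A,\alpha)$.

\emph{Uniformity.} The line $(X,\alpha)$ is isomorphic to $\mathbf1$ by \eqref{eq:lines}, so $H_A$ has a unit vector of degree zero. Let $\gamma\in\Gamma_{H_A}$. By transitivity, a reversible transformation maps the corresponding state to a state of degree $\gamma$. Being pure, invertible and trace-preserving, its image under $G$ is $\Ad U$ for a unitary $U$ of degree $\gamma$. Hence $\dim(H_A)_{\delta+\gamma}=\dim(H_A)_\delta$ for all $\delta$. The finite set $\Gamma_{H_A}$ is thus closed under addition, so it is a subgroup, and all its degrees have the same multiplicity.
\end{proof}

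\subsection{Dilation of transformations and tests}

The dilation theorem of \cite{chiribella14} now takes a concrete form, and extends to sharp measurements.

\begin{corollary}\label{cor:dil}
Suppose that the regular causal theory $\Theta$ satisfies Purification.
\begin{enumerate}
\item Every transformation $\tM:A\to B$ has a pure dilation with environment $E=AB$. Explicitly,
\[
G(\tM)(Z)=\Tr_{H_E}\big(VZV^\dagger\big)
\]
for a linear contraction $V:H_A\to H_E\otimes H_B$ of degree zero, which is an isometry if $\tM$ is a channel. For $\tM$ in the interior of its cone, no environment of smaller Hilbert space dimension suffices.
\item Every test has the form $\tM_x=e_x\,\tU(\tI_A\otimes\eta)$, where $\eta$ is a deterministic pure state, $\tU$ is reversible, and $\{e_x\}$ is a test on the environment whose effects are mutually orthogonal projectors.
\end{enumerate}
\end{corollary}

\begin{proof}
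(a) By \eqref{eq:cp}, $G(\tM)=\sum_k\Ad K_k$ with at most $\dim\Hom_\delta(H_A,H_B)$ operators of each degree $\delta$. By uniformity, this dimension equals $\dim(H_A\otimes H_B)_{-\delta}$. So $H_E$ has orthonormal vectors $v_k$ with $\deg v_k=-\deg K_k$. Put $Vy=\sum_kv_k\otimes K_ky$. Then $V^\dagger V=\sum_kK_k^\dagger K_k\le1$, with equality for a channel. Conversely, any pure dilation yields $\dim H_E$ Kraus operators. For an interior $\tM$ these must span all operators $H_A\to H_B$, so $\dim H_E\ge\dim H_A\dim H_B$.

(b) Take a system $Q$ with $\dim H_Q\ge2$. The degree-zero part of $H_Q^{\otimes n}$ has dimension $(\dim H_Q)^n/|\Gamma_{H_Q}|$, so for large $n$ it contains orthonormal vectors $w_x$, one for each outcome. Let $V_x$ be the operator given by (a) for $\tM_x$. The isometry $\sum_xw_x\otimes V_x$ defines a pure dilation of the channel $\sum_x\tM_x$. Let $e_x$ be the projector onto $w_x$, tensored with the identity on the rest of the environment, and add the complementary projector to one outcome. Applying $e_x$ gives $\tM_x$. By Proposition~\ref{prop:choi}(d,e), the dilation has the form $\tU(\tI_A\otimes\eta)$ after a pure state is appended to its environment.
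\end{proof}

Part (b) is Ozawa's theorem, and for tests with trivial output it is Naimark's theorem. It implies the readout axiom of \cite{chiribella14}. Purity preservation is Proposition~\ref{prop:pure}, and pure sharpness holds because $\{\alpha^\dagger,\Tr-\alpha^\dagger\}$ is a test. Theorem~\ref{thm:main} therefore also classifies the regular ``sharp theories with purification'' of \cite{cs16,blss}.

\subsection{Real and complex quantum theory}

\begin{corollary}
Suppose that the regular causal theory $\Theta$ satisfies Purification.
\begin{enumerate}
\item All correlations obtained by local measurements on a multipartite state are quantum correlations. In particular, Tsirelson's bound holds.
\item The deterministic pure states of every system form a connected set iff all $\Gamma_{H_A}$ are trivial, that is, iff $\Theta$ is real or complex quantum theory on its systems.
\item Local tomography holds iff all $\Gamma_{H_A}$ are trivial and $\K=\C$.
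\end{enumerate}
\end{corollary}

\begin{proof}
(a) States are positive operators and measurements are positive operator-valued measures. For homogeneous functionals, the product \eqref{eq:sign} differs from the ordinary tensor product by an overall sign. So products of effects are ordinary tensor products of positive operators.

(b) The deterministic pure states of $A$ form one projective space for each element of $\Gamma_{H_A}$.

(c) Let $H_A$ have $g$ sectors of dimension $n$. Then $H_{AA}$ has $g$ sectors of dimension $gn^2$. Local tomography requires $\dim\St_\R(AA)=(\dim\St_\R(A))^2$. For $\K=\C$ this reads $g^3n^4=g^2n^4$, so $g=1$. For $\K=\R$ it reads $2(gn^2+1)=(n+1)^2$, which forces $g=n=1$ for every system, contrary to R1. Conversely, complex quantum theory is locally tomographic.
\end{proof}

Part (c) recovers the reconstruction from purification and local tomography in \cite{nakahira}.

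The classification rests on the conditions R1--R3. It does not cover non-convex theories, which the framework of \cite{chiribella14} allows, or infinite-dimensional systems. It also uses uniqueness of purification for every purifying system. If uniqueness is required only for one designated purifying system, there are further examples even with local tomography \cite{nakahira}.

\end{document}
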